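\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\dn}[1]{\frac{d#1}{d\nu}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Mean Field Games Driven by Jump-diffusions\\ with Controlled and Degenerate Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global-in-time classical well-posedness of the master equation for displacement monotone mean field games with affine dynamics, in which the players control the volatility and the jump size as well as the drift. The equation is fully nonlinear and nonlocal, and no ellipticity is imposed: the controlled diffusion may have any rank and may vanish. The main step is a regularity theorem for the HJB integro-partial differential equation of a single player. For convex costs that are uniformly convex in the control, we show that the value function is as smooth in space as the costs, and that the optimal feedback is Lipschitz, on an arbitrary horizon. Convexity thus plays the role that ellipticity has in the Evans--Krylov and Schauder theories. The proof is probabilistic. We show that the energy of the Jacobian flow cannot concentrate in time, deduce moments of all orders, and use them to close an estimate on the Hessian of the value function.
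\end{abstract}

\section{Introduction}

The master equation describes the value of a mean field game (MFG) as a function of time, of the state of one player and of the distribution of the others. When only the drift is controlled, its classical solvability is well understood. We refer to \cite{CDLL,CD,CCD} for Lasry--Lions monotone games, to \cite{Ahuja,GMMZ} for displacement monotonicity, to \cite{BMM} for degenerate noise, and to \cite{JM} for interaction through the controls. For uncontrolled L\'evy noise we refer to \cite{JR}, and for jump-diffusions on a short horizon to \cite{LZ}.

Much less is known when the control enters the noise, since the equation is then nonlinear in its highest derivatives. The MFG system with a controlled generator is studied in \cite{CJK}. Open-loop equilibria of monotone games with controlled volatility are treated in \cite{JT,BH} by forward-backward stochastic differential equations (FBSDEs). The closest results on the master equation are those of Mou, Zhang and Zhou \cite{MZZ1,MZZ2}. They obtain local well-posedness for non-degenerate controlled diffusions, and global well-posedness for separable Hamiltonians with Lasry--Lions monotone data. Bensoussan, Huang, Tang and Yam \cite{BHTY} solve mean field type control problems for degenerate jump-diffusions under convexity, and obtain a classical solution of the HJB equation when the volatility and the jumps are uncontrolled. In their last section they predict, under the same restriction, that the master equation with jumps is classically solvable for $C^3$ data.

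More precisely, we consider a player who chooses $\alpha=(v,w)$ and whose state follows
\begin{equation}\label{sde}
dX_s=b(X_s,\alpha_s)\,ds+\sum_j\sigma^j(X_s,v_s)\,dB^j_s+\int_E\gamma(X_{s-},w_s,e)\,\mathring N(de,ds),
\end{equation}
with affine coefficients. Given a flow of measures $m$, the player minimizes $\E[\int_t^Tf(X_s,m_s,\alpha_s)ds+g(X_T,m_T)]$. The generator of \eqref{sde} is
\[
\cL^\alpha\varphi(x)=b\cdot D\varphi(x)+\frac12\sum_j\sigma^j\cdot D^2\varphi(x)\sigma^j+\int_E\big[\varphi(x+\gamma)-\varphi(x)-\gamma\cdot D\varphi(x)\big]\lambda(de),
\]
and the master equation is
\begin{equation}\label{master}
\left\{\begin{aligned}
&\partial_tV+\min_\alpha\big\{f(x,\mu,\alpha)+\cL^\alpha V(t,\cdot,\mu)(x)\big\}
+\int_{\R^n}\cL^{\hat\alpha(t,y,\mu)}\Big[\dn V(t,x,\mu)(\cdot)\Big](y)\,\mu(dy)=0,\\
&V(T,x,\mu)=g(x,\mu),
\end{aligned}\right.
\end{equation}
where $\hat\alpha(t,x,\mu)$ is the minimizer. Our main result, Theorem~\ref{thm:master}, is that \eqref{master} has a unique classical solution on every horizon under displacement monotonicity. We know of no earlier global classical theory for a master equation whose volatility is both controlled and degenerate.

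The obstacle already appears in the HJB equation of one player with costs $F$ and $G$,
\begin{equation}\label{hjb}
\partial_tu+\min_\alpha\big\{F(t,x,\alpha)+\cL^\alpha u(t,\cdot)(x)\big\}=0,\qquad u(T,\cdot)=G.
\end{equation}
The optimal volatility depends on $D^2u$. The last term of \eqref{master} requires two derivatives of the optimal trajectory in its starting point, and hence more than two derivatives of $u$. For uniformly parabolic equations these come from the Evans--Krylov theorem \cite{Evans,Kry82} and Schauder estimates. For degenerate Bellman equations the general theory stops at bounded second derivatives \cite{Kry80,Lions}. We prove in Theorem~\ref{thm:reg} that, in our convex setting, $u$ is as smooth in $x$ as $F$ and $G$.

The $L^2$ method for monotone FBSDEs \cite{HP,PW}, on which \cite{BHTY} rests, gives one derivative of the optimal control, in $L^2(dt\otimes d\mathbb P)$. We recall it in Section~\ref{sec:L2} and claim no novelty for that section. It cannot give a second derivative, whose equation has a source that is quadratic in the first one. When the volatility is uncontrolled, the missing integrability is automatic, because the control is a Lipschitz function of the state and the adjoint state. Here the control also depends on the martingale integrand of the adjoint equation, and even higher moments are a known difficulty \cite{Yong}. We proceed in three steps.
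\begin{enumerate}
\item The Jacobian flows of all problems with given bounds form a relatively compact set in $L^2$. Their energy on short time intervals is therefore uniformly small.
\item By the Markov property this smallness holds conditionally, which yields moments of all orders. This step adapts the slicing argument for BMO martingales; see \cite{DT}.
\item The Lipschitz constant of $D^2u$ then satisfies a linear inequality in which its own coefficient is the small energy of the first step. This bounds it, and makes the feedback Lipschitz.
\end{enumerate}
The derivative in $\mu$ is then constructed from a tagged player, in the spirit of \cite{BLPR,CDLL,CCD}.

Section~\ref{sec:pre} formulates the problem, and Section~\ref{sec:L2} contains the $L^2$ theory. In Section~\ref{sec:reg} we prove the regularity theorem. Section~\ref{sec:mfg} treats the equilibrium and its dependence on the distribution, and Section~\ref{sec:master} solves \eqref{master}. Section~\ref{sec:sum} states what is left open. The proof of Proposition~\ref{prop:L2} is in Appendix~\ref{app}.

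\section{Preliminaries and problem formulation}\label{sec:pre}

\subsection{Probability spaces and notations}

Let $B=(B^j)$ be a finite-dimensional Brownian motion. Let $N$ be an independent Poisson random measure with $\sigma$-finite intensity $\lambda(de)ds$ on $E\times[0,T]$, and let $\mathring N$ be its compensated version. The filtration $(\F_s)$ is the usual augmentation of the one generated by $B$, $N$ and an independent atomless $\sigma$-field $\F_0$. We write $\jb x=(1+|x|^2)^{1/2}$. An independent copy of a random variable $Z$ is written $\widehat Z$, with expectation $\widehat\E$.

The space $\cM^2(t,T)$ consists of the square-integrable predictable controls $\alpha=(v,w)$ with values in $\R^{d_1}\times\R^{d_2}$; either component may be absent. For $p\ge2$, $\cE_p$ is the space of pairs $\theta=(X,\alpha)$ with
\[
\|\theta\|_p^p:=\E\Big[\sup_{s\le T}|X_s|^p+\int_0^T|\alpha_s|^pds\Big]<\infty .
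\]
A pair started at time $t$ is extended to $[0,t)$ by its initial state and the zero control.

\subsection{Wasserstein space and derivatives of functionals}

We equip $\cP_2=\cP_2(\R^n)$ with the distance $W_2$ and put $|\mu|_2=W_2(\mu,\delta_0)$. The linear functional-derivative of $k:\cP_2\to\R$ is a continuous function $\dn k(\mu)(y)$, of at most quadratic growth in $y$ locally uniformly in $\mu$, such that
\begin{equation}\label{flat}
k(\mu')-k(\mu)=\int_0^1\!\!\int\dn k\big(\mu+r(\mu'-\mu)\big)(y)\,(\mu'-\mu)(dy)\,dr .
\end{equation}
If its gradient in $y$ is continuous and has linear growth, then $\xi\mapsto k(\Law(\xi))$ has derivative $D_y\dn k(\Law(\xi))(\xi)$ in $L^2$; see \cite{CD}.

\subsection{Problem formulation}

\noindent\textbf{(A1)} The coefficients are
\[
b=b_0+b_1x+b_2\alpha,\qquad \sigma^j=\sigma_0^j+\sigma_1^jx+\sigma_2^jv,\qquad \gamma=\gamma_0(e)+\gamma_1(e)x+\gamma_2(e)w .
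\]
The functions $\gamma_0,\gamma_1,\gamma_2$ are bounded, and $\int_E(|\gamma_0|^2+|\gamma_1|^2+|\gamma_2|)d\lambda<\infty$. One of the following holds.
\begin{enumerate}
\item[(i)] $b_1=\sigma_1^j=\gamma_1=0$. In this case we set $\varpi(x)=1$.
\item[(ii)] The component $w$ is absent, and $(I+\gamma_1(e))^{-1}$ exists and is bounded. In this case we set $\varpi(x)=\jb x$.
\end{enumerate}

Assumption (A1) is in force throughout. A pair $\theta\in\cE_2$ is \emph{admissible from $(t,\xi)$} if it solves \eqref{sde} with $X_t=\xi$. A pair $\zeta=(Y,\beta)$ is \emph{homogeneous from $(t,\eta)$} if it solves the same equation without $b_0,\sigma_0^j,\gamma_0$ and $Y_t=\eta$. The homogeneous pairs from $(t,0)$ form a space $\cN_t$. On it $\|\zeta\|_2$ is equivalent to the norm of $\beta$, so we identify $\cN_t$ with $\cM^2(t,T)$.

We first study a single player, with costs $F(s,x,\alpha)$ and $G(x)$. On the costs, $D$ denotes differentiation in $(x,\alpha)$. Fix $\lambda_v>0$. The class $\mathcal C(L)$ consists of the $(F,G)$ satisfying the following.
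\begin{enumerate}
\item[(C1)] $F=F^1(s,x,v)+F^2(s,x,w)$. The costs and their derivatives in $(x,\alpha)$ up to third order are continuous. The functions $F(s,\cdot)-\frac{\lambda_v}2|\alpha|^2$ and $G$ are convex.
\item[(C2)] $|DF(s,x,0)|+|DG(x)|\le L\varpi(x)$, \ $|D^2F|+|D^2G|\le L$, \ $|D^3F|+|D^3G|\le L/\varpi(x)$.
\item[(C3)] $|DF(s,x,\alpha)-DF(s',x,\alpha)|\le L|s-s'|^{1/2}$.
\end{enumerate}
We put
\[
\Phi(\theta)=\E\Big[\int_t^TF(s,\theta_s)ds+G(X_T)\Big],\qquad u(t,x)=\inf\{\Phi(\theta):\theta\text{ admissible from }(t,x)\},
\]
and we write
\[
D^k\Phi(\theta)[\zeta^1,\dots,\zeta^k]=\E\Big[\int_t^TD^kF(s,\theta_s)[\zeta^1_s,\dots,\zeta^k_s]ds+D^kG(X_T)[Y^1_T,\dots,Y_T^k]\Big].
\]
Constants $C$ depend only on the coefficients in (A1), on $T$, $\lambda_v$ and $L$, and on the parameters shown as subscripts.

We make three comments on these assumptions.
\begin{enumerate}
\item There is no rank or smallness condition on $\sigma$ or $\gamma$. For instance, $dX=v\,dB$ with a scalar $B$ gives $\partial_tu+\min_{v\in\R^n}\{\frac12v\cdot D^2u\,v+F(v)\}=0$. Its diffusion has rank at most one, in a direction that depends on $D^2u$.
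\item Case (i) allows controlled jumps and non-quadratic control costs, with costs that are Lipschitz in $x$. Case (ii) allows multiplicative noise and quadratic growth, and contains linear-quadratic problems. Its decay condition on third derivatives resembles the one that \cite{BHTY} imposes on the second derivatives of the dynamics.
\item The Brownian and jump noises are controlled by different components with additive costs, as the different noises are in \cite{BHTY}. Both components may act on the drift.
\end{enumerate}

\section{Optimality condition and Jacobian flow}\label{sec:L2}

\begin{lemma}\label{lem:mono}
Let $\cA_k$ and $\cA$ be maps of a Hilbert space into itself that are Lipschitz and strongly monotone with common constants. They have unique zeros $h_k$ and $h$, and $|h_k-h|\le C|\cA_k(h)|$. In particular, $h_k\to h$ if $\cA_k\to\cA$ pointwise.
\end{lemma}

\begin{proof}
The map $I-c\cA$ is a contraction for small $c>0$. The estimate is strong monotonicity.
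\end{proof}

We apply this lemma on $\cN_t$, to both nonlinear and linear equations. Pointwise convergence always comes from dominated convergence. In particular, if uniformly bounded coefficient processes converge in measure, their products with a fixed $L^2$ process converge in $L^2$. The initial time may vary too. Indeed, let $\Pi_t$ be multiplication by $\mathbf 1_{[t,T]}$, which is strongly continuous in $t$, and apply the lemma to $\Pi_t\cA\Pi_t+I-\Pi_t$ on $\cM^2(0,T)$.

Continuity \emph{in the costs} refers to locally uniform convergence, with three derivatives in $(x,\alpha)$ and a fixed $L$. The next statement does not use (C3).

\begin{proposition}\label{prop:L2}
Assume (C1) and (C2).
\begin{enumerate}
\item[(i)] For $\xi\in L^2(\F_t)$ there is a unique optimal pair $\theta^{t,\xi}$, characterized by
\begin{equation}\label{foc}
D\Phi(\theta^{t,\xi})[\chi]=0\qquad\text{for all }\chi\in\cN_t .
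\end{equation}
The map $x\mapsto\theta=\theta^{t,x}$ is $C^1$ into $\cE_2$. Its derivative $\partial_\eta\theta=(\partial_\eta X,\partial_\eta\alpha)$ is the homogeneous pair from $(t,\eta)$ such that
\begin{equation}\label{jac}
D^2\Phi(\theta)[\partial_\eta\theta,\chi]=0\qquad\text{for all }\chi\in\cN_t ,
\end{equation}
and $\|\partial_\eta\theta\|_2\le C|\eta|$. Both pairs are continuous in $(t,x)$ and in the costs.
\item[(ii)] We have $|Du|\le C\varpi$. The Hessian $M:=D^2u$ is continuous, $0\le M\le CI$, and
\begin{equation}\label{hess}
M(t,x)[\eta,\eta]=D^2\Phi(\theta)[\partial_\eta\theta,\partial_\eta\theta]=\min\big\{D^2\Phi(\theta)[\zeta,\zeta]:\zeta\text{ homogeneous from }(t,\eta)\big\}.
\end{equation}
\item[(iii)] The function $u$ is a $C^{1,2}$ solution of \eqref{hjb}. The minimizer $\hat\alpha=(\hat v,\hat w)$ in \eqref{hjb} is unique and continuous. An admissible pair is optimal if and only if $\alpha_s=\hat\alpha(s,X_{s-})$ a.e.
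\item[(iv)] We have $|\hat\alpha|\le C\varpi$, and
\begin{equation}\label{fb}
\begin{aligned}
|\hat v(t,x)-\hat v(t,x')|&\le C\big(|x-x'|+\varpi(x)|M(t,x)-M(t,x')|\big),\\
|\hat w(t,x)-\hat w(t,x')|&\le C|x-x'| .
\end{aligned}
\end{equation}
For every $p$, the variable $\sup_s|X_s^{t,x}|$ is in $L^p$, and
\begin{equation}\label{weight}
\E\sup_s\Big[\Big(\frac{\varpi(X^{t,x}_s)}{\varpi(x)}\Big)^p+\Big(\frac{\varpi(x)}{\varpi(X^{t,x}_s)}\Big)^p\Big]\le C_p .
\end{equation}
\end{enumerate}
\end{proposition}

Equation \eqref{foc} is the maximum principle, and \eqref{jac} is the Jacobian flow of the associated FBSDEs, both written without the adjoint processes.

\section{Regularity of the value function}\label{sec:reg}

In this section $(F,G)\in\mathcal C(L)$. Time integrals are stopped at $T$.

\subsection{Non-concentration of the energy}

\begin{lemma}\label{lem:conc}
There is a function $\omega$, with $\omega(\delta)\to0$ as $\delta\downarrow0$, such that for all $(F,G)\in\mathcal C(L)$ and all $t,x,x',\eta$,
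\[
\E\int_t^{t+\delta}|\partial_\eta\alpha^{t,x}_s|^2ds\le\omega(\delta)|\eta|^2,\qquad
\E\int_t^{t+\delta}|\alpha^{t,x}_s-\alpha^{t,x'}_s|^2ds\le\omega(\delta)|x-x'|^2 .
\]
\end{lemma}

\begin{proof}
The second bound follows from the first by integrating along the segment from $x$ to $x'$. A relatively compact subset of $\cM^2(0,T)$ has uniformly integrable squares. It is therefore enough to show that the controls $\partial_\eta\alpha^{t,x}$ with $|\eta|\le1$, taken over all costs and starting points, form a relatively compact set.

Take a sequence $(F_k,G_k,t_k,x_k,\eta_k)$, with $t_k$ and $\eta_k$ convergent, and let $\theta^k$ be the optimal pairs. By \eqref{jac} and Lemma~\ref{lem:mono}, it suffices to find a subsequence along which $D^2F_k(s,\theta^k_s)$ and $D^2G_k(X^k_T)$ converge in measure.

Suppose first that $x_k$ is bounded, so that we may assume it converges. In case (A1)-(i) this is no restriction, since a translation preserves the dynamics and the class $\mathcal C(L)$. By (C2), (C3) and the Arzel\`a--Ascoli theorem, the gradients of the costs converge locally uniformly along a subsequence. The third derivatives are bounded, so by interpolation the Hessians converge locally uniformly too. By \eqref{foc} and Lemma~\ref{lem:mono}, $\theta^k$ converges in $\cE_2$. Hence the Hessians along $\theta^k$ converge in measure.

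It remains to treat case (A1)-(ii) with $R_k:=\jb{x_k}\to\infty$. Divide the state and the control by $R_k$. This divides $b_0,\sigma_0^j,\gamma_0$ by $R_k$, and replaces the costs by $R_k^{-2}F_k(s,R_kx,R_k\alpha)$ and $R_k^{-2}G_k(R_kx)$. The values of the Hessians along the optimal pair do not change. The new gradients are still locally bounded and equicontinuous, and the new third derivatives are bounded by $L/|x|$. Along a subsequence, therefore, $x_k/R_k$ converges, the gradients converge locally uniformly, and the Hessians converge locally uniformly on $\{x\ne0\}$. By Lemma~\ref{lem:mono}, $\theta^k/R_k$ converges in $\cE_2$ to some $(X,\alpha)$. By \eqref{weight} and Fatou's lemma, $\inf_s|X_s|>0$ a.s. So the Hessians along the optimal pairs again converge in measure.
\end{proof}

\subsection{Moments of the Jacobian flow}

We use two classical inequalities. The first is Garsia's lemma \cite[Chapter VI]{DM}. Let $A$ be continuous, adapted and nondecreasing on $[r,r']$, with $A_r=0$. If $\E[A_{r'}-A_\tau|\F_\tau]\le\E[Z|\F_\tau]$ for all stopping times $\tau\in[r,r']$, then $\|A_{r'}\|_{L^q}\le q\|Z\|_{L^q}$ for $q\ge1$. The second is Kunita's inequality \cite{Kunita}: for predictable $h$ and $p\ge2$,
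\[
\E\sup_s\Big|\int_r^s\!\!\int_Eh\,d\mathring N\Big|^p\le C_p\E\Big[\Big(\int\!\!\int_E|h|^2d\lambda\,ds\Big)^{p/2}+\int\!\!\int_E|h|^pd\lambda\,ds\Big].
\]

\begin{lemma}\label{lem:mom}
For $q\ge1$, the difference $(Y,\beta)=\theta^{t,x}-\theta^{t,x'}$ satisfies
\[
\E\Big[\sup_s|Y_s|^{2q}+\Big(\int_t^T|\beta_s|^2ds\Big)^q\Big]\le C_q|x-x'|^{2q}.
\]
The same bound holds for $\partial_\eta\theta^{t,x}$, with $|\eta|$ in place of $|x-x'|$.
\end{lemma}

\begin{proof}
Take $[r,r']\subset[t,T]$ of length at most $\delta\le1$. Put $A_s=\int_r^s|\beta|^2$ and $S=\sup_{[r,r']}|Y|$. All moments of $S$ are finite by Proposition~\ref{prop:L2}-(iv).

Conditionally on $\F_s$, the two controls still satisfy the feedback relation after time $s$. They are therefore the optimal controls from $(s,X^{t,x}_s)$ and $(s,X_s^{t,x'})$. Lemma~\ref{lem:conc} gives
\[
\E[A_{r'}-A_s\,|\,\F_s]\le\omega(\delta)|Y_s|^2,\qquad s\in[r,r'].
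\]
Both sides have right-continuous versions, so the inequality extends to stopping times. Garsia's lemma with $Z=\omega(\delta)S^2$ yields
\begin{equation}\label{gar}
\|A_{r'}\|_{L^q}\le q\,\omega(\delta)\|S\|_{L^{2q}}^2 .
\end{equation}
By the bound on $\hat w$ in \eqref{fb}, the jump coefficient of $Y$ is at most $C(|\gamma_1(e)|+|\gamma_2(e)|)|Y_{s-}|$. The Burkholder--Davis--Gundy and Kunita inequalities then give
\[
\|S\|_{L^{2q}}^2\le C_q\Big(\|Y_r\|_{L^{2q}}^2+\|A_{r'}\|_{L^q}+\delta^{1/q}\|S\|^2_{L^{2q}}\Big).
\]
Choose $\delta$ so that $C_q(q\omega(\delta)+\delta^{1/q})\le\frac12$. Then $\|S\|_{L^{2q}}^2\le2C_q\|Y_r\|_{L^{2q}}^2$, and \eqref{gar} bounds $A_{r'}$. Iterating over at most $\lceil T/\delta\rceil$ intervals proves the first claim. The second follows by Fatou's lemma.
\end{proof}

\subsection{Higher derivatives of the value function}

Lemma~\ref{lem:mom} improves the integrability of $\partial_\eta\alpha$ in the sample point, but not yet in time. The next theorem supplies the latter.

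\begin{theorem}\label{thm:reg}
Assume (A1), and let $(F,G)\in\mathcal C(L)$.
\begin{enumerate}
\item[(i)] For all $t,x,x'$,
\[
|D^2u(t,x)-D^2u(t,x')|\le\frac{C|x-x'|}{\varpi(x)+\varpi(x')},\qquad|\hat\alpha(t,x)-\hat\alpha(t,x')|\le C|x-x'| .
\]
\item[(ii)] The map $x\mapsto\theta^{t,x}$ is $C^1$ into every $\cE_p$ and $C^2$ into $\cE_2$, with
\begin{equation}\label{second}
\|\partial\theta^{t,x}\|_p\le C_p,\qquad\|\partial^2\theta^{t,x}\|_2\le C/\varpi(x).
\end{equation}
These derivatives are continuous in $(t,x)$ and in the costs. Moreover $u$ is $C^3$ in $x$.
\item[(iii)] Let $k\ge3$. If the derivatives of $F$ and $G$ in $(x,\alpha)$ up to order $k$ are continuous and have polynomial growth, then the same is true of the derivatives of $u$ in $x$ up to order $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Put $d(x,x')=|x-x'|/(\varpi(x)+\varpi(x'))$. For $r>0$ define
\[
K(t)=\sup\Big\{\frac{|M(s,x)-M(s,x')|}{d(x,x')+r}:\ s\in[t,T],\ x,x'\in\R^n\Big\},
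\]
with $K(t)=0$ for $t>T$. This function is nonincreasing, and it is finite because $M$ is bounded. We bound it independently of $r$.

By (C2),
\begin{equation}\label{hlip}
|D^2F(s,x,\alpha)-D^2F(s,x',\alpha')|\le C\,\frac{|x-x'|+|\alpha-\alpha'|}{\varpi(x)+\varpi(x')},
\end{equation}
and likewise for $G$. To see this in case (A1)-(ii), let $|x|\ge|x'|$. If $|x-x'|\ge\jb x/2$, use the bound on $D^2F$. Otherwise $\varpi\ge\jb x/2$ on the segment, and we use the bound on $D^3F$.

Let $\theta=\theta^{t,x}$, $\theta'=\theta^{t,x'}$ and $\Delta=\sup_sd(X_s,X'_s)$. Apply H\"older's inequality, Lemma~\ref{lem:mom}, and \eqref{weight} for whichever of $x,x'$ has the larger norm. This gives
\begin{equation}\label{Delta}
\|\Delta\|_{L^2}\le C\,d(x,x').
\end{equation}
Both controls are given by the feedback, so \eqref{fb} and \eqref{hlip} imply
\[
|D^2F(s,\theta'_s)-D^2F(s,\theta_s)|\le C(1+K(s))(\Delta+r)\qquad\text{a.e.}
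\]
Let $|\eta|=1$ and $\zeta=(Y,\beta)=\partial_\eta\theta$. This pair attains the minimum \eqref{hess} at $x$, and it is a competitor at $x'$. Hence
\begin{align}
(M(t,x')-M(t,x))[\eta,\eta]&\le\big(D^2\Phi(\theta')-D^2\Phi(\theta)\big)[\zeta,\zeta]\notag\\
&\le C\,\E\Big[(\Delta+r)\Big(|Y_T|^2+\int_t^T(1+K(s))|\zeta_s|^2ds\Big)\Big].\label{key}
\end{align}

Put $I_\delta=\int_t^{t+\delta}|\zeta_s|^2ds$. Lemma~\ref{lem:conc} gives $\|I_\delta\|_{L^1}\le\omega(\delta)+C\delta$. Lemma~\ref{lem:mom} bounds $|Y_T|^2+\int_t^T|\zeta_s|^2ds$ in $L^4$. By interpolation,
\[
\|I_\delta\|_{L^2}\le\varepsilon(\delta):=C(\omega(\delta)+C\delta)^{1/3}.
\]
Split the integral in \eqref{key} at $t+\delta$, and use the Cauchy--Schwarz inequality and \eqref{Delta}. The right-hand side is at most
\[
C\big[1+\varepsilon(\delta)K(t)+K(t+\delta)\big]\big(d(x,x')+r\big).
\]
Now exchange $x$ and $x'$, and take the supremum over $\eta$, $x$, $x'$ and initial times in $[t,T]$. We obtain
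\[
K(t)\le C\big[1+\varepsilon(\delta)K(t)+K(t+\delta)\big],
\]
with $C$ independent of $r$ and $\delta$. Fix $\delta$ with $C\varepsilon(\delta)\le\frac12$. Then $K(t)\le2C(1+K(t+\delta))$, and finitely many iterations bound $K(0)$. Letting $r\downarrow0$ gives the estimate on $D^2u$. The estimate on $\hat\alpha$ follows from \eqref{fb}.

(ii) By (i) and Lemma~\ref{lem:mom}, $x\mapsto\theta^{t,x}$ is Lipschitz into every $\cE_p$. Interpolating with Proposition~\ref{prop:L2}-(i) shows that it is $C^1$ into every $\cE_p$, with the stated continuity.

Let $\theta^h=\theta^{t,x+h\eta'}$. The quotient $(\partial_\eta\theta^h-\partial_\eta\theta)/h$ lies in $\cN_t$, and by \eqref{jac},
\[
D^2\Phi(\theta^h)\Big[\frac{\partial_\eta\theta^h-\partial_\eta\theta}h,\chi\Big]=-\frac{D^2\Phi(\theta^h)-D^2\Phi(\theta)}h[\partial_\eta\theta,\chi].
\]
Since $(\theta^h-\theta)/h$ converges in $\cE_4$ and $\partial_\eta\theta\in\cE_4$, the right-hand side converges in the dual norm of $\cN_t$. By Lemma~\ref{lem:mono}, the quotient converges to the solution in $\cN_t$ of
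\[
D^2\Phi(\theta)[\partial^2_{\eta\eta'}\theta,\chi]=-D^3\Phi(\theta)[\partial_\eta\theta,\partial_{\eta'}\theta,\chi].
\]
The same lemma gives its continuity. By (C2), \eqref{weight} and H\"older's inequality, the right-hand side has norm at most $C|\eta||\eta'|/\varpi(x)$. This proves \eqref{second}. Finally we differentiate \eqref{hess}. The terms containing $\partial^2\theta\in\cN_t$ vanish by \eqref{jac}, so
\begin{equation}\label{third}
D^3u(t,x)[\eta,\eta,\eta']=D^3\Phi(\theta)[\partial_\eta\theta,\partial_\eta\theta,\partial_{\eta'}\theta].
\end{equation}

(iii) Suppose that $1\le j\le k-3$ and that $x\mapsto\theta^{t,x}$ is $C^j$ into every $\cE_p$, with derivatives that are jointly continuous and polynomially bounded. This holds for $j=1$.

The $j$-th derivative solves a linear equation with the form $D^2\Phi(\theta)$, whose source is polynomial in the lower derivatives. Taking difference quotients as in (ii) shows that the map is $C^{j+1}$ into $\cE_2$. We may then differentiate \eqref{third} $j$ times, because the derivative of order $j+1$ occurs only linearly, multiplied by factors that lie in every $L^p$. Thus $u$ is $C^{j+3}$ in $x$.

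By the implicit function theorem applied to \eqref{grad} below, $\hat\alpha$ is $C^{j+1}$ in $x$. Its first derivative is bounded and the higher ones have polynomial growth. The differentiability of stochastic flows with such coefficients \cite{Kunita} gives the induction hypothesis for $j+1$.
\end{proof}

\section{The equilibrium and its derivative in the distribution}\label{sec:mfg}

We now make the following assumptions on $f$ and $g$.

\medskip
\noindent\textbf{(A2)} The costs and their derivatives in $(x,\alpha)$ up to third order are continuous in $(x,\mu,\alpha)$, and $|D^2f|+|D^2g|\le L$. For every $R$ there is $L_R$ such that $(f(\cdot,\mu,\cdot),g(\cdot,\mu))\in\mathcal C(L_R)$ when $|\mu|_2\le R$.

\medskip
\noindent\textbf{(A3)} The functions $f,g,Df,Dg$ have linear functional-derivatives, which are jointly continuous together with two derivatives in $y$. For $h\in\{Df,Dg\}$, both $D_y\dn h$ and $D_y^2\dn h$ are bounded by $L$. For $h\in\{f,g\}$ and $|\mu|_2\le R$,
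\[
\Big|D_y\dn h\Big|\le L_R\big(\varpi(x)+\varpi(y)+|\alpha|\big),\qquad\Big|D^2_y\dn h\Big|\le L_R\big(\varpi(x)+|\alpha|\big).
\]

\noindent\textbf{(A4)} (Displacement monotonicity.) For all square-integrable $(X,\alpha)$ and $(X',\alpha')$, with $\mu=\Law(X)$ and $\mu'=\Law(X')$,
\begin{align*}
\E\big[(Df(X,\mu,\alpha)-Df(X',\mu',\alpha'))\cdot(X-X',\alpha-\alpha')\big]&\ge\lambda_v\E|\alpha-\alpha'|^2,\\
\E\big[(Dg(X,\mu)-Dg(X',\mu'))\cdot(X-X')\big]&\ge0 .
\end{align*}

An example in case (A1)-(i) is $g(x,\mu)=\int\jb{x-y}\mu(dy)$. An example in case (A1)-(ii) is $g(x,\mu)=\frac12|x-\Theta\int y\,\mu(dy)|^2$, for any matrix $\Theta$ such that $I-\Theta$ has nonnegative symmetric part. The game need not be potential.

For a continuous flow $m$, we write $\Phi_m$ and $u^m$ for the objects of Section~\ref{sec:pre} with $F(s,\cdot)=f(\cdot,m_s,\cdot)$ and $G=g(\cdot,m_T)$. An \emph{equilibrium} from $(t,\xi)$ is an admissible pair that minimizes $\Phi_m$, where $m_s=\Law(X_s)$. Constants $C_R$ are valid for $|\mu|_2\le R$.

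\begin{proposition}\label{prop:eq}
Under (A1)--(A4), there is a unique equilibrium from each $(t,\xi)$. Its flow $m=m^{t,\mu}$ depends on $\xi$ only through $\mu=\Law(\xi)$, is continuous in $(t,\mu)$, and satisfies $m^{s,m_s}=m$ on $[s,T]$. The associated costs belong to $\mathcal C(C_R)$. The function
\[
V(t,x,\mu):=u^{m^{t,\mu}}(t,x)
\]
is continuous together with $D_xV$ and $D^2_xV$, and
\begin{equation}\label{bx}
|D_xV|\le C(\varpi(x)+|\mu|_2),\qquad0\le D_x^2V\le CI .
\end{equation}
\end{proposition}

\begin{proof}
For an admissible pair $\theta=(X,\alpha)$ from $(t,\xi)$, let $\cA(\alpha)$ be the restriction of $D\Phi_{\Law(X)}(\theta)$ to $\cN_t$. By \eqref{foc}, the equilibria are the zeros of $\cA$. This map is Lipschitz by (A2) and (A3), and strongly monotone by (A4). Lemma~\ref{lem:mono} gives a unique zero, the bound $\|\theta\|_2\le C(1+\|\xi\|_{L^2})$, and continuity in $(t,\xi)$ for $\F_0$-measurable $\xi$.

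The frozen costs satisfy (C1) and (C2). Proposition~\ref{prop:L2} therefore gives $|\alpha_s|\le C_R\varpi(X_{s-})$, and hence $W_2(m_s,m_{s'})\le C_R|s-s'|^{1/2}$. By (A3) this implies (C3), so the feedback is Lipschitz by Theorem~\ref{thm:reg}.

Run this feedback from another initial variable of law $\mu$, or from time $s$ with law $m_s$. It produces the same flow, and hence an equilibrium. Uniqueness gives the dependence on $\mu$ alone and the flow property.

The continuity of $V$, $D_xV$ and $D_x^2V$ follows from Proposition~\ref{prop:L2}. Its proof also gives \eqref{bx}, since the Hessians of the costs are bounded by $L$ and their gradients at $\alpha=0$ by $C(\varpi(x)+|\mu|_2)$.
\end{proof}

\begin{theorem}\label{thm:dV}
Under (A1)--(A4), $V$ has a linear functional-derivative. It is continuous in $(t,x,\mu,y)$ together with two derivatives in $y$, and
\begin{equation}\label{by}
\Big|D_y\dn V\Big|\le C_R(\varpi(x)+\varpi(y)),\qquad\Big|D_y^2\dn V\Big|\le C_R\,\varpi(x).
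\end{equation}
\end{theorem}

\begin{proof}
To treat the running and terminal costs together, put $f_s=f$ for $s<T$, $f_T=g$, and $\varrho(ds)=ds+\delta_T(ds)$ on $[t,T]$.

\emph{Step 1: variation of the equilibrium.} Let $\xi,\xi'$ have laws $\mu,\mu'$. Put $\mu^h=(1-h)\mu+h\mu'$, $m^h=m^{t,\mu^h}$ and $m=m^0$. Let $\theta^h=(X^h,\alpha^h)$ and $\theta'^h$ be the optimal pairs for $\Phi_{m^h}$ from $\xi$ and $\xi'$. As $h\downarrow0$ they converge in $\cE_2$ to the pairs $\theta$ and $\theta'$ corresponding to $h=0$. The law of the solution of the feedback equation is linear in the initial law, so
\begin{equation}\label{mix}
m^h_s=\Law(X^h_s)+h\big(\Law(X'^h_s)-\Law(X^h_s)\big).
\end{equation}
Put $\rho_s=\Law(X'_s)-m_s$ and
\[
\ell_\rho[\chi]=\E\int\Big(\int\dn{(Df_s)}(X_s,m_s,\alpha_s)(y')\,\rho_s(dy')\Big)\cdot\chi_s\,\varrho(ds).
\]
By \eqref{flat}, \eqref{mix} and (A3), the optimality condition \eqref{foc} for $\theta^h$ reads
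\[
\cA(\alpha^h)=-h\,\ell_\rho+o(h)\qquad\text{in the dual of }\cN_t.
\]
The G\^ateaux derivative of $\cA$ at $\alpha$ is the following bilinear form, in which $\zeta=(Y,\beta)$:
\[
\mathfrak a[\zeta,\chi]=D^2\Phi_m(\theta)[\zeta,\chi]+\E\int\widehat\E\Big[D_y\dn{(Df_s)}(X_s,m_s,\alpha_s)(\widehat X_s)\widehat Y_s\Big]\cdot\chi_s\,\varrho(ds).
\]
It is bounded, coercive on $\cN_t$ by (A4), and strongly continuous in $\theta$. Write $\cA(\alpha^h)-\cA(\alpha)$ as the average of these forms along the segment, applied to $\theta^h-\theta$. Lemma~\ref{lem:mono} then shows that $(\theta^h-\theta)/h$ converges to the solution $\zeta^\rho=(Y^\rho,\beta^\rho)\in\cN_t$ of
\begin{equation}\label{lin}
\mathfrak a[\zeta^\rho,\cdot]=-\ell_\rho .
\end{equation}

\emph{Step 2: variation of the value.} Let $\theta^{x,h}$ and $\theta^x$ be optimal from $(t,x)$ for $m^h$ and $m$. Then
\[
(\Phi_{m^h}-\Phi_m)(\theta^{x,h})\le V(t,x,\mu^h)-V(t,x,\mu)\le(\Phi_{m^h}-\Phi_m)(\theta^x).
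\]
We have $\theta^{x,h}\to\theta^x$ in $\cE_2$. By \eqref{mix}, Step 1 and (A3), both bounds divided by $h$ converge to
\begin{equation}\label{W}
\E\int\Big\{\int\dn{f_s}(X^x_s,m_s,\alpha_s^x)(y')\rho_s(dy')+\widehat\E\Big[D_y\dn{f_s}(X^x_s,m_s,\alpha^x_s)(\widehat X_s)\cdot\widehat Y^\rho_s\Big]\Big\}\varrho(ds).
\end{equation}
Call this quantity $W(t,x,\mu,y)$ when $\mu'=\delta_y$, that is, when $\rho_s=\Law(X^{t,y}_s)-m_s$. Formulas \eqref{lin} and \eqref{W} are linear in $\rho$. Hence for general $\mu'$ the limit is $\int W\,d\mu'$, and $\int W\,d\mu=0$.

\emph{Step 3: regularity in $y$.} The form $\mathfrak a$ does not depend on $y$. The variable $y$ enters only through terms $\E\varphi(X_s^{t,y})$, where $\varphi$ is $\dn{(Df_s)}$ or $\dn{f_s}$ with its other arguments frozen. By Theorem~\ref{thm:reg}-(ii), such a term is $C^2$ in $y$, with derivatives
\[
\E\big[D\varphi\cdot\partial X^{t,y}_s\big]\qquad\text{and}\qquad\E\big[D^2\varphi[\partial X^{t,y}_s,\partial X^{t,y}_s]+D\varphi\cdot\partial^2X_s^{t,y}\big].
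\]
For $\varphi=\dn{(Df_s)}$ both are bounded. So $y\mapsto\ell_\rho$, and by \eqref{lin} also $y\mapsto\zeta^\rho$, are $C^2$ with bounded derivatives. The second term of \eqref{W} thus contributes at most $C_R\varpi(x)$ to each derivative of $W$.

For the first term we use (A3), \eqref{weight} and \eqref{second}. Its first derivative is bounded by $C_R(\varpi(x)+\varpi(y))$. Its second derivative is bounded by
\[
C_R\Big(\varpi(x)+\frac{\varpi(x)+\varpi(y)}{\varpi(y)}\Big)\le 3C_R\,\varpi(x).
\]

Finally, let $(t,x,\mu,y)$ vary along a convergent sequence, realizing the initial laws by $\F_0$-measurable variables that converge in $L^2$. Proposition~\ref{prop:eq} and Theorem~\ref{thm:reg}-(ii) show that $\theta$, $\theta^x$, $X^{t,y}$ and the two derivatives of $X^{t,y}$ converge. By Lemma~\ref{lem:mono}, so do $\zeta^\rho$ and its two derivatives in $y$. Hence $W$, $D_yW$ and $D_y^2W$ are continuous. Integrating along segments gives \eqref{flat} with $\dn V=W$.
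\end{proof}

\section{Master integro-partial differential equation}\label{sec:master}

A \emph{classical solution} of \eqref{master} is a function $U$ that satisfies the equation at every point, satisfies the bounds \eqref{bx} and \eqref{by}, and is continuous together with $\partial_tU$, $D_xU$, $D^2_xU$, $\dn U$, $D_y\dn U$ and $D_y^2\dn U$. By \eqref{bx} and \eqref{grad}, the minimizer in \eqref{master} is then unique, continuous, and bounded by $C(\varpi(x)+|\mu|_2)$.

\begin{theorem}\label{thm:master}
Under (A1)--(A4), for every $T>0$, the function $V$ is the unique classical solution of \eqref{master}. The unique equilibrium is given by the feedback $\hat\alpha(s,X_{s-},m_s)$, which is Lipschitz in the state.
\end{theorem}

\begin{proof}
Let $U$ have a linear functional-derivative as in Theorem~\ref{thm:dV}. Let $(X,\alpha)$ be admissible, with $m_s=\Law(X_s)$. By \eqref{flat} and It\^o's formula,
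\begin{equation}\label{chain}
U(r,x,m_{s'})-U(r,x,m_s)=\int_0^1\E\int_s^{s'}\cL^{\alpha_\tau}\Big[\dn U\big(r,x,m_s+h(m_{s'}-m_s)\big)\Big](X_\tau)\,d\tau\,dh .
\end{equation}
By \eqref{by}, the integrand is bounded by $C_R\varpi(x)(\varpi(X_\tau)+|\alpha_\tau|)^2$.

\emph{Existence.} Let $m=m^{t,\mu}$. By the flow property, $V(s,\cdot,m_s)=u^m(s,\cdot)$. In particular the equilibrium control is $\hat\alpha(s,X_{s-},m_s)$, and
\[
V(t+h,x,\mu)-V(t,x,\mu)=\big[u^m(t+h,x)-u^m(t,x)\big]-\big[V(t+h,x,m_{t+h})-V(t+h,x,\mu)\big].
\]
Divide by $h$ and let $h\downarrow0$. The first bracket is handled by \eqref{hjb}. The second is handled by \eqref{chain}, the continuity of $\hat\alpha$, Theorem~\ref{thm:dV} and uniform integrability. Thus $V$ has a right derivative in $t$, given by \eqref{master}. This derivative and $V$ are both continuous, so $V$ is $C^1$ in $t$.

\emph{Uniqueness.} Let $U$ be a classical solution, with minimizer $\tilde\alpha$. Fix $(t,x,\mu)$ and $\xi$ of law $\mu$, and take partitions $(t_j)$ of $[t,T]$ whose mesh tends to zero as $k\to\infty$. Define $\theta^k=(X^k,\alpha^k)$ from $(t,\xi)$ by
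\[
\alpha^k_s=\tilde\alpha(t_j,X^k_{t_j},m^k_{t_j})\quad\text{for }s\in(t_j,t_{j+1}],\qquad m^k_s=\Law(X^k_s).
\]
Define $\theta^{k,x}$ from $(t,x)$ by the same rule, with the same flow $m^k$. Linear growth gives $\E[\sup_s|X^k_s|^4\,|\,\xi]\le C_R\jb\xi^4$. Hence the variables $|X^k_s|^2$ are uniformly integrable, and the measures $m_s^k$ lie in a compact subset of $\cP_2$. Since $\tilde\alpha$ is continuous,
\begin{equation}\label{euler}
\E\int_t^T|\alpha^k_s-\tilde\alpha(s,X^k_s,m^k_s)|^2ds\to0,
\end{equation}
and the same holds for $\theta^{k,x}$.

By \eqref{chain} and \eqref{master}, the function $u^k(s,\cdot)=U(s,\cdot,m^k_s)$ is piecewise $C^1$ in $s$. It solves the HJB equation \eqref{hjb} for the flow $m^k$ up to an error $e_k$, where
\[
|e_k(s,z)|\le C_R\,\varpi(z)\,\big\|\alpha^k_s-\tilde\alpha(s,X^k_s,m^k_s)\big\|_{L^2}.
\]
For an admissible pair $\theta'=(X',\alpha')$ from $(t,\xi')$, It\^o's formula gives
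\[
\Phi_{m^k}(\theta')=\E\,U(t,\xi',\mu)+\E\int_t^T\big(\Gamma_s+e_k(s,X'_s)\big)ds .
\]
Here $\Gamma_s$ is the excess of $f+\cL^{\alpha'_s}u^k$ over its minimum, so that $0\le\Gamma_s\le C|\alpha'_s-\tilde\alpha(s,X'_s,m^k_s)|^2$. Apply this identity to $\theta^k$, to $\theta^{k,x}$, and to the optimal pairs for $\Phi_{m^k}$, which are bounded in $\cE_2$. By \eqref{euler},
\[
\Phi_{m^k}(\theta^k)=\min\Phi_{m^k}+o(1),\qquad u^{m^k}(t,x)=U(t,x,\mu)+o(1),
\]
where the minimum is over pairs from $(t,\xi)$. The functional $\Phi_{m^k}$ is strongly convex with Lipschitz gradient, so the first relation gives $\cA(\alpha^k)\to0$. By strong monotonicity, $\theta^k$ converges to the equilibrium, and so $m^k\to m^{t,\mu}$. The second relation then gives $U(t,x,\mu)=V(t,x,\mu)$.
\end{proof}

\section{Summary and future work}\label{sec:sum}

We showed that convexity gives the degenerate Bellman equation \eqref{hjb} the spatial regularity of its costs, and deduced global classical well-posedness of the master equation \eqref{master}. For the dynamics in (A1), this confirms the prediction of \cite{BHTY} at the predicted $C^3$ regularity, and removes its restriction to uncontrolled noise.

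Our results do not cover common noise, or dynamics that are nonlinear or depend on the distribution. We also do not know whether one control component may act on both $B$ and $N$. In that case a jump can occur while $\partial_\eta\alpha$ is large, and the proof of Lemma~\ref{lem:mom} fails. Finally, the modulus in Lemma~\ref{lem:conc} comes from compactness, so our constants are not explicit. A quantitative form of that lemma, valid in a random environment, would be the natural route to common noise.

\appendix
\section{Proof of Proposition~\ref{prop:L2}}\label{app}

(i) As a function of the control, $\Phi$ is $\lambda_v$-strongly convex with Lipschitz gradient. Lemma~\ref{lem:mono} gives \eqref{foc} and the continuity of $\theta^{t,x}$. Comparison with the zero control shows that the norm of $\alpha^{t,x}$ is at most $C\varpi(x)$.

The quotient $\zeta^h=(\theta^{t,x+h\eta}-\theta)/h$ is homogeneous from $(t,\eta)$, and
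\[
\int_0^1D^2\Phi(\theta+rh\zeta^h)[\zeta^h,\chi]\,dr=0\qquad\text{for all }\chi\in\cN_t .
\]
Let $\zeta_\eta$ be the homogeneous pair from $(t,\eta)$ with zero control. Taking $\chi=\zeta^h-\zeta_\eta$ gives $\|\zeta^h\|_2\le C|\eta|$. The Hessians in the last display therefore converge in measure as $h\to0$. Lemma~\ref{lem:mono} gives the convergence of $\zeta^h$ to the solution of \eqref{jac}, and the continuity of this solution.

(ii) By \eqref{foc}, $Du\cdot\eta=D\Phi(\theta)[\zeta_\eta]$, which is bounded by $C\varpi(x)|\eta|$. Differentiating again gives $M[\eta,\eta]=D^2\Phi(\theta)[\partial_\eta\theta,\zeta_\eta]$. By \eqref{jac} we may replace $\zeta_\eta$ by $\partial_\eta\theta$. Equation \eqref{jac} is also the optimality condition for the convex minimum in \eqref{hess}. The bounds on $M$ and its continuity follow.

(iii) Put $\mathfrak h(s,r,x,\alpha)=F(s,x,\alpha)+\cL^\alpha u(r,\cdot)(x)$. It is continuous, and it is $\lambda_v$-strongly convex in $\alpha$ because $u$ is convex. Its minimum over $\alpha$ is continuous, with at most quadratic growth in $x$. The dynamic programming principle \cite{OS} and It\^o's formula for $u(t+h,\cdot)$ give
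\[
u(t,x)-u(t+h,x)=\min_\alpha\E\int_t^{t+h}\mathfrak h(s,t+h,X_s,\alpha_s)\,ds .
\]
For an upper bound, use a constant control. For a lower bound, use the optimal pair and replace $\mathfrak h$ by its minimum. Thus the right derivative of $u$ in $t$ is $-\min_\alpha\mathfrak h(t,t,x,\alpha)$, which is continuous. So $u$ is $C^{1,2}$ and solves \eqref{hjb}.

For every admissible pair from $(t,\xi)$, It\^o's formula now gives
\[
\Phi(\theta)=\E\,u(t,\xi)+\E\int_t^T\Big[\mathfrak h(s,s,X_s,\alpha_s)-\min_\alpha\mathfrak h(s,s,X_s,\alpha)\Big]ds .
\]
The optimal value equals $\E\,u(t,\xi)$ for simple $\xi$, and by continuity for all $\xi$. This proves the characterization of optimal pairs.

(iv) Write $b_2\alpha=b_2'v+b_2''w$. The first order conditions for $\hat\alpha$ are
\begin{equation}\label{grad}
\begin{aligned}
0&=F_v(t,x,v)+(b_2')^\top Du(t,x)+\sum_j(\sigma_2^j)^\top M(t,x)\sigma^j(x,v),\\
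0&=F_w(t,x,w)+(b_2'')^\top Du(t,x)+\int_E\gamma_2^\top\big[Du(t,x+\gamma(x,w,e))-Du(t,x)\big]\lambda(de).
\end{aligned}
\end{equation}
They are decoupled, and strongly monotone in $v$ and $w$ respectively. At $\alpha=0$ the right-hand sides are bounded by $C\varpi(x)$, so $|\hat\alpha|\le C\varpi$. Now replace $x$ by $x'$, keeping $\alpha=\hat\alpha(t,x)$. The first line changes by at most $C(|x-x'|+\varpi(x)|M(t,x)-M(t,x')|)$. The second changes by at most $C|x-x'|$, since $\gamma_2\in L^1(\lambda)$. This proves \eqref{fb}.

It remains to prove the moment bounds. For $|\alpha|\le C\varpi(x)$ we have $\cL^\alpha\jb x^q\le C_q\jb x^q$ for all $q>0$, and in case (A1)-(ii) for all real $q$. For the jump term, Taylor's formula handles the marks $e$ with $|\gamma|\le\jb x/2$. The other marks have uniformly bounded measure. For them $\jb{x+\gamma}\le C\jb x$, and in case (A1)-(ii) also $\jb{x+\gamma}\ge\jb x/C$, because $(I+\gamma_1)^{-1}$ and $\gamma_0$ are bounded. Hence $e^{-C_qs}\jb{X_s}^q$ is a nonnegative supermartingale. The maximal inequality with $q=\pm2p$ gives the moments and \eqref{weight}. \qed

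\end{document}
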